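\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\pw}{\mathcal P}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathfrak H}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\begin{document}
\title{The Second Uniform Indiscernible and a Woodin Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If every real has a sharp and the second uniform indiscernible is $\aleph_2$, then there is an inner model with a Woodin cardinal; if subsets of $\omega_1$ also have sharps, then $\mathbf{\Delta}^1_2$ determinacy holds.\footnote{2020 {\em Mathematics Subject Classification.} 03E45, 03E15, 03E55, 03E60. {\em Key words and phrases.} Uniform indiscernibles, Martin--Solovay tree, core model, Woodin cardinal.}
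\end{abstract}

\hd{1. Introduction and Definitions.}\medskip

The background theory throughout is ZFC + ``every real has a sharp''.

In this theory Martin and Solovay \cite{MSo} represent the $\Sigma^1_3$ sets by a tree $T_2$. Its cardinality is that of the second uniform indiscernible $u_2$, so is $\aleph_1$ or $\aleph_2$. Hjorth \cite{Hj} proved that in the second case $L[T_2]$ has only countably many reals. He deduced that sufficiently correct canonical inner models then get $\omega_1$ wrong, and took this as a sign that $u_2=\aleph_2$ is hard to force. Steel and Welch \cite{SW} confirmed this by deriving an inner model with a strong cardinal from $u_2=\aleph_2$. Theirs is the best lower bound I know of; see \cite{DV} for a recent account. In the other direction, theorems of Shelah and Woodin \cite[2.64, 3.17]{Wo} show that $u_2=\aleph_2$ can be forced from a Woodin cardinal with a measurable above it.

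Here we raise the lower bound to a Woodin cardinal. The two bounds now differ only by the measurable on top, and the second case above never occurs within the range of the core model $K$.

The proof first shows that $u_2=\aleph_2$ makes countable mice iterate past all mice of size $\aleph_1$. This link between $u_2$ and the mouse order comes from work of Hjorth, Steel and Welch; see \cite[\S7D]{CMIP} and \cite{SW}. The new step is Claim 4, in which an iteration tree is amalgamated with itself over a countable hull. It lets us show that the extender derived from that hull must have its fragments in $K$, however many strong cardinals $K$ has. The step combines coheirs, from model theory \cite{LP}, with the familiar technique of taking hulls of iteration trees \cite{Mi,Sc2}.

\hd{1.1. Definition:} $u_2$ is the least ordinal above $\omega_1$ which is an indiscernible of every $L[x]$, for $x$ a real. Equivalently, $u_2=\sup_x(\omega_1^+)^{L[x]}$. ``There is an inner model with a Woodin cardinal'' means that some $\delta$ is Woodin in $L[Q]$ for some $Q\subseteq\delta$. We write $(*)$ for the statement:
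\begin{quote}
there is no $A\subseteq\omega_1$ such that $L[A]$ has an inner model with a Woodin cardinal.
\end{quote}

\hd{1.2. Notation:} Premice and normal iteration trees are as in \cite{Out}. Call a premouse {\em plain} if it is passive and 1-small, satisfies ZFC$^-$, has a largest cardinal, and has no Woodin cardinal. A {\em mouse} will be a plain premouse whose countable elementary substructures are iterable for countable stacks of countable normal trees. A phalanx $(M,M',\mu)$ is {\em iterable} if every countable phalanx elementarily embedded in it is iterable for countable normal trees; in particular $M'$ must be wellfounded.

A mouse $N$ {\em outiterates} a mouse $P$ if, in their comparison, the last model on the $P$ side is a proper initial segment of the last model on the $N$ side. The main branch on the $P$ side then does not drop. If $N$ does not outiterate $P$, then the main branch on the $N$ side does not drop, and its last model is an initial segment of the last model on the $P$ side.

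A {\em hull} is an elementary substructure of $(H_\chi,\in,<)$, where $\chi$ is a large regular cardinal and $<$ is a wellorder.

\hd{1.3. Iterability Lemma} (standard; see \cite{CMIP,Out,JS}){\bf :} Assume $(*)$.

(i) A normal tree of limit length on a plain premouse, or on a phalanx of plain premice, has at most one cofinal wellfounded branch.

(ii) For countable plain premice and countable phalanxes of them, iterability is $\Pi^1_2$ in the codes. It is absolute between $V$ and any inner model in which the object is countable.

(iii) Mice of size at most $\aleph_1$ are iterable for normal trees of length $<\omega_2$, and any two can be compared by such trees.

(iv) A plain premouse which embeds elementarily into an initial segment of an iterate of a mouse is a mouse. $\Box$\medskip

The point is that the correct branch through $\T$ is identified by the first level of $L[M(\T)]$ at which $\delta(\T)$ fails to be Woodin. By $(*)$ this level exists when $|\T|\le\aleph_1$. For (iii), work in an $L[A]$ in which the objects concerned have size at most $\aleph_1$.

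We quote four more results. Their proofs relativize to a real, and we use them in that form.

\hd{1.4. Theorem} (Steel--Welch \cite{SW}){\bf :} If $u_2=\aleph_2$, then every real belongs to an inner model with a strong cardinal. $\Box$

\hd{1.5. Theorem} (Jensen--Steel \cite[1.1]{JS}){\bf :} Suppose there is no inner model with a Woodin cardinal. Then $K$ exists, is iterable, and computes successors of singular cardinals correctly. The set of proper initial segments of $K|\omega_1$ is definable over $J_{\omega_1}(\mathbb R)$. $\Box$

\hd{1.6. Theorem} (Schindler \cite[2.1]{Sch}){\bf :} Suppose there is no inner model with a Woodin cardinal, and $j$ is the ultrapower embedding of $V$ by a normal measure. Then $j\res K$ is the embedding along the nondropping main branch of a normal tree on $K$ with last model $j(K)$. $\Box$

\hd{1.7. Maximality Lemma} (Steel){\bf :} Suppose there is no inner model with a Woodin cardinal. There is a mouse $W$, with $W|\omega_2=K|\omega_2$, which has the following property. If $\gamma<\omega_1$ and $E$ is a $(\gamma,\omega_1)$-extender over $W$ whose ultrapower map $i_E$ sends $K|\gamma$ to $K|\omega_1$, then $(W,\Ult(W,E),\omega_1)$ is not iterable.

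\medskip\noindent Proof: We recall the argument, which is that of \cite[8.6]{CMIP}, with thick sets as in \cite{JS}. Let $W$ be a soundness witness for $K|\omega_2$. (If the witness has no largest cardinal, take the stack over it, so that $W$ is plain.) Thus two embeddings of $W$ which agree on a thick set agree on $K|\omega_2$.

Suppose the phalanx is iterable, and compare it with $W$. By universality the two sides have the same last model and neither main branch drops. The branch embeddings, like $i_E$, fix a thick set. Let $j$ be the embedding on the $W$ side.

If the main branch on the phalanx side began at $W$, its embedding would move an ordinal below $\omega_1$ and agree with $j$ on $K|\omega_2$. The first extenders on the two branches would then be compatible, which is impossible. So it begins at $\Ult(W,E)$, its embedding $k$ is the identity on $\omega_1$, and $j=k\circ i_E$ on $K|\omega_2$.

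All extenders used have length above $\omega_1$, so the first extender $F$ on the branch of $j$ satisfies $F\res\omega_1=E$. By the initial segment condition, $E\res\nu\in K$ for all $\nu<\omega_1$. Since $i_E(f)(\gamma)<\omega_1$ for every $f:\gamma\to\gamma$ in $K$, these fragments witness that $\gamma$ is Shelah, hence Woodin, in $K$. This is a contradiction. $\Box$

\bigskip
\hd{2. $u_2=\aleph_2$ gives a Woodin cardinal.}

\hd{2.1. Theorem} (ZFC + every real has a sharp){\bf :} Suppose $u_2=\aleph_2$. Then for every real $z$ there is $A\subseteq\omega_1$ such that $L[A]$ has an inner model which contains $z$ and has a Woodin cardinal.

\medskip\noindent Proof: We suppress $z$. In general, one uses $z$-premice and considers only models containing $z$. So assume $u_2=\aleph_2$ and $(*)$. We shall contradict 1.7 inside a suitable $L[A]$.

\hd{Claim 1:} For every real $x$ there are a countable mouse $N$ and a stack $\langle\T_\alpha:\alpha<\omega_1\rangle$ of countable normal trees on $N$, none dropping on its main branch, whose direct limit has height greater than $(\omega_1^+)^{L[x]}$.\medskip

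By 1.4, $x$ lies in an inner model with three measurable cardinals. Take a countable elementary substructure of a long rank initial segment of that model, and iterate its third measure out of the universe. This leaves an inner model $M$ with two measurables such that $x\in M\subseteq L[y]$ for some real $y$. By $(*)$, $M$ has no inner model with a Woodin cardinal. (The second measurable is kept only so that 1.6 can be used in its original setting.)

Work in $M$. Let $j$ be the ultrapower map by a normal measure $U$ on the least measurable $\kappa$, and let $\T$ be the tree given by 1.6. Let $\theta$ be the successor of the least singular strong limit cardinal of cofinality greater than $\kappa$. Then $j(\theta)=\theta$, and $\theta$ is a successor cardinal of $K$, so $K|\theta$ is a mouse.

All embeddings along the main branch of $\T$ fix $\theta$. Let $\alpha$ be the first node of that branch after which it uses no critical point below $\theta$. The extenders used on the branch up to $\alpha$ have length less than $\theta$. By normality, so do all extenders of $\T\res(\alpha+1)$. We may therefore read $\T\res(\alpha+1)$ as a tree $\T'$ on $K|\theta$, with last model $j(K|\theta)$ and embedding $j\res(K|\theta)$.

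Still in $M$, collapse a countable elementary substructure of a large $V_\eta$ containing $x$, $U$ and $\T'$. Let $\bar M$ be the result, and let $\bar U$, $\bar\T$, $N$ be the images of $U$, $\T'$, $K|\theta$. By 1.3(ii), $N$ is a mouse in $V$.

Iterate $\bar M$ by $\bar U$, obtaining wellfounded models $\bar M_\alpha$ and maps $j_{\alpha\beta}$. Put $\T_\alpha=j_{0\alpha}(\bar\T)$. This is a tree on $j_{0\alpha}(N)$ whose embedding is the restriction of $j_{\alpha,\alpha+1}$. So the $\T_\alpha$ form a stack with direct limit $j_{0,\omega_1}(N)$. The measurable cardinal of $j_{0,\omega_1}(\bar U)$ is $\omega_1$, so this limit has height above $(\omega_1^+)^{\bar M_{\omega_1}}$. Finally, later iterates contain $x$, are arbitrarily tall, and have the same subsets of $\omega_1$ as $\bar M_{\omega_1}$. Hence $(\omega_1^+)^{\bar M_{\omega_1}}\ge(\omega_1^+)^{L[x]}$.

\hd{Claim 2:} Every mouse $P$ of size $\aleph_1$ is outiterated by a countable mouse.\medskip

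For a countable mouse $M$, consider the triples $(R,\vec{\mathcal S},\xi)$ such that:

(i) $R$ is a countable plain premouse which embeds elementarily into an initial segment of the last model of a countable normal tree on $M$;

(ii) $\vec{\mathcal S}$ is a countable stack of countable normal trees on $R$, none dropping on its main branch, and $\xi$ is an ordinal of its last model.

\noindent All models in these trees are required to be wellfounded. Put $(R,\vec{\mathcal S}',\xi')\prec_M(R,\vec{\mathcal S},\xi)$ if $\vec{\mathcal S}'$ extends $\vec{\mathcal S}$ and $\xi'$ is below the image of $\xi$.

Each such $R$ is a mouse, and by 1.3(i) each such stack follows its strategy. So $\prec_M$ is wellfounded. It is $\mathbf\Sigma^1_2$ in the codes, so by the Kunen--Martin theorem its rank $r(M)$ is less than $\omega_2$.

Write $P$ as the union of a continuous chain of countable elementary substructures, with collapses $\bar P_\gamma$ for $\gamma<\omega_1$. As $u_2=\aleph_2$, there is a real $x$ with
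$$(\omega_1^+)^{L[x]}>\sup_{\gamma<\omega_1}r(\bar P_\gamma).$$
Take $N$ and $\vec\T$ from Claim 1.

Suppose $N$ does not outiterate $P$. Collapse a countable hull containing the comparison and the chain. This shows that $N$ satisfies (i) with $M=\bar P_\gamma$, for some $\gamma$. By induction, the $\prec_M$-rank of $(N,\vec\T\res\alpha,\xi)$ is at least the image of $\xi$ in the direct limit of $\vec\T$. Thus $r(\bar P_\gamma)>(\omega_1^+)^{L[x]}$, contrary to the choice of $x$.

\medskip
Say that a sequence $\vec B=\langle B_\xi:\xi<\omega_1\rangle$ of subsets of $\omega_1$ {\em captures} a premouse $P$ if, for club many $\gamma<\omega_1$,
$$\pw(\gamma)\cap P\subseteq\{B_\xi\cap\gamma:\xi<\gamma\}.$$
By acceptability, this depends only on $P|\omega_1$.

\hd{Claim 3:} Every mouse $P$ of size $\aleph_1$ is captured by some sequence.\medskip

Take $N$ from Claim 2. Let $\T$ and $\U$ be the padded comparison trees on $P$ and $N$, with models $P_\alpha$ and $N_\alpha$. For $\alpha<\omega_1$ the model $N_\alpha$ is countable, and hence so are the extenders used at stage $\alpha$. The last model of $\U$ is uncountable. So the comparison reaches stage $\omega_1$, and $P_{\omega_1}|\omega_1=N_{\omega_1}|\omega_1$.

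Let $X$ be a countable hull containing the trees, let $\gamma=X\cap\omega_1$, and let $\pi$ be the inverse of its collapse. Then $\gamma$ lies on both branches to $\omega_1$, past all drops, and $i^\U_{\gamma,\omega_1}=\pi\res N_\gamma$ has critical point $\gamma$. Hence
\begin{equation}\label{agree}
\pw(\gamma)\cap P_{\omega_1}=\pw(\gamma)\cap N_{\omega_1}\subseteq N_\gamma .
\end{equation}
In particular, a countable ordinal has only countably many subsets in $P_{\omega_1}$.

\hd{Subclaim:} The branch $[0,\omega_1]_T$ does not drop, and its embedding $e$ maps $\omega_1$ into $\omega_1$.\medskip

Suppose not. We check that $i^\T_{\gamma,\omega_1}$ agrees with $\pi$ on $\pw(\gamma)\cap P_\gamma$. If the branch drops, it drops to a countable model, and the agreement holds as it does for $\U$.

If it does not drop, let $\mu<\omega_1$ be least with $e(\mu)\ge\omega_1$. Then $\sup e[\mu]$ is countable, and $D\mapsto e(D)\cap\sup e[\mu]$ is one-to-one on $\pw(\mu)\cap P$. So $P|(\mu^+)^P$ is countable, as are its images at countable nodes of the branch. Hence $i^\T_{\gamma,\omega_1}$ agrees with $\pi$ on its image at $\gamma$. That image includes $\pw(\gamma)\cap P_\gamma$, because $e(\mu)\ge\omega_1$.

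In either case the first extenders used after $\gamma$ on the two branches are compatible. As in the proof of the comparison lemma, this is impossible. The subclaim follows.

\medskip
Let $\vec B$ enumerate $\{e^{-1}[Z]:Z\in\pw(\omega_1)\cap N_{\omega_1}\}$, and take $X$ as above with $\vec B\in X$. Given $D\in\pw(\gamma)\cap P$, we have $e(D)\cap\gamma\in N_\gamma$ by (\ref{agree}). Put $Z=\pi(e(D)\cap\gamma)$. Then $e^{-1}[Z]\in X$, so it is $B_\xi$ for some $\xi<\gamma$. Since $\gamma$ is closed under $e$, we get $B_\xi\cap\gamma=D$. This proves Claim 3.

\hd{Claim 4:} Let $P$ be a mouse of size $\aleph_1$. Let $\U$ be a normal tree of length $\lambda+1<\omega_2$ on a countable mouse $N$, with wellfounded models $N_\alpha$. Let $i:P\to Q$ be elementary, where $Q$ is a proper initial segment of $N_\lambda$. Let $X$ be a countable hull containing these objects, and let $\gamma=X\cap\omega_1$.

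Then there are a mouse $R$ and elementary maps $\sigma,\tau:P\to R$ such that
\begin{equation}\label{key}
\sigma(a)\in\tau(D)\iff a\in B
\end{equation}
whenever $a\in[\omega_1]^n$, $B\in X$, $B\subseteq[\omega_1]^n$, and $D=B\cap[\gamma]^n$ belongs to $P$.\medskip

Let $\HH=(H_\chi,\in)$. There are a structure $\HH^*$, not necessarily wellfounded, and elementary maps $s,t:\HH\to\HH^*$ which agree on $X$ and satisfy
\begin{equation}\label{fs}
\HH^*\models\varphi(s(a),t(b))\ \Longrightarrow\ \HH\models\varphi(\bar a,b)\text{ for some }\bar a\in X.
\end{equation}
This is the usual coheir construction. Take the elementary diagram of $\HH$ twice, in constants $s(a)$ and in constants $t(a)$. Add $s(a)=t(a)$ for $a\in X$. Add $\neg\varphi(s(a),t(b))$ whenever no $\bar a\in X$ satisfies $\varphi(\bar a,b)$. A finite part of this theory holds in $\HH$ when $t$ is read as the identity and the finitely many $s(a)$ are read as suitable elements of $X$, since $X\prec\HH$. Now apply compactness.

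Let $\U^*=s(\U)=t(\U)$, with tree order $<^*$, models $M^*_\beta$ and extenders $F^*_\beta$. Let
$$S=s[\lambda+1]\cup t[\lambda+1].$$
As a union of two wellordered sets, $S$ is wellordered by the ordinals of $\HH^*$. Its order type is less than $\omega_2$. We shall show that the nodes in $S$ form a genuine iteration tree on $N$. Below, $u$ and $v$ range over $\{s,t\}$.

We first describe the order on $S$. For $\zeta\in X\cap(\lambda+1)$, let $\zeta^-=\sup\{\xi+1:\xi\in X\cap\zeta\}$. Call the nonempty intervals $[\zeta^-,\zeta)$ {\em gaps}; they partition $(\lambda+1)\setminus X$. For a gap, $\zeta^-$ and $\zeta$ are limit ordinals. Also $\zeta^-<_U\zeta$, because $[0,\zeta)_U$ is a club in $\zeta$ belonging to $X$.

If $\alpha<\alpha'$ are not in the same gap, some element of $X$ lies in $[\alpha,\alpha']$, so $u(\alpha)<v(\alpha')$. If $\alpha,\alpha'$ are both in the gap $[\zeta^-,\zeta)$, then $s(\alpha)<t(\alpha')$. Otherwise $t(\alpha')\le s(\alpha)<t(\zeta)$, and (\ref{fs}) would put an element of $X$ in the gap.

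So $S$ is obtained from $\lambda+1$ by replacing each gap with its $s$-image followed by its $t$-image. Moreover, $s(\zeta^-)$ and $t(\zeta^-)$ both lie on the branch to $s(\zeta)=t(\zeta)$. Therefore
\begin{equation}\label{gap}
s(\zeta^-)<^*t(\zeta^-)<^*s(\zeta)=t(\zeta).
\end{equation}

\hd{Subclaim:} If $\alpha\le\lambda$ is a limit ordinal and $\beta$ is the least element of $S$ above $u[\alpha]$, then $\beta\le^*u(\alpha)$.\medskip

By the description of $S$ we have $\beta=u(\alpha)$, except in two cases arising from a gap $[\zeta^-,\zeta)$. If $u=s$ and $\alpha=\zeta$, then $\beta=t(\zeta^-)$. If $u=t$ and $\alpha=\zeta^-$, then $\beta=s(\zeta^-)$. Both cases are covered by (\ref{gap}).

\hd{Subclaim:} There are a normal tree $\X$ on $N$, indexed by $S$, with wellfounded models $M_\beta$ and extenders $F_\beta$, and maps $\rho_\beta:M_\beta\to M^*_\beta$, such that:

(a) the tree order, drops and degrees of $\X$ are those of $\U^*$ restricted to $S$;

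(b) $\rho_\beta$ is a near $\deg(\beta)$-embedding taking $F_\beta$ to $F^*_\beta$, these maps commute with the branch embeddings, and $\rho_\beta$ agrees with $\rho_\xi$ below $\mathrm{lh}(F_\xi)$ for $\xi<\beta$;

(c) if $\beta=u(\alpha)$, then $u[N_\alpha]\subseteq\mathrm{ran}(\rho_\beta)$.\medskip

This is a copying construction, by induction along $S$. We use the Shift Lemma in the form which preserves near embeddings; see \cite[1.3]{SS}, and \cite[7.1]{Sc1} and \cite[\S4]{Sc2}. Its proof is an induction on the tree being copied, here $\X$. Of the target tree it uses only first order facts and the commutativity and agreement in (b). So it does not matter that $\U^*$ is illfounded or has nodes outside $S$. As usual, maps on type 3 premice are extended to the unsquashed structures. They preserve $\nu$: a near embedding cannot send $\nu$ too low, and by (c) the target's $\nu$ is in the range.

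Begin with $M_0=N$ and $\rho_0=s\res N$. This equals $t\res N$, since $N\subseteq X$.

{\em Successor steps.} Let $\beta=u(\alpha)$ with $\alpha<\lambda$. The next element of $S$ is $\beta+1=u(\alpha+1)$. By (c), $F^*_\beta$ is either the top extender of $M^*_\beta$ or in the range of $\rho_\beta$. Let $F_\beta$ be the corresponding extender of $M_\beta$.

The $<^*$-predecessor $\eta$ of $\beta+1$ is the $u$-image of the $\U$-predecessor of $\alpha+1$, so $\eta\in S$. By the agreement in (b), $F_\beta$ is longer than the earlier extenders of $\X$, and $\eta$ is the least node of $S$ with $\mathrm{crit}(F_\beta)<\nu(F_\eta)$. By (c), the initial segment of $M^*_\eta$ to which $F^*_\beta$ is applied is either $M^*_\eta$ or in the range of $\rho_\eta$. So the rules for normal trees apply $F_\beta$ to the corresponding segment of $M_\eta$. The degree is the same, as $\rho_\eta$ is a near embedding.

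The ultrapower $M_{\beta+1}$ is wellfounded by 1.3(i) and (iii), and the Shift Lemma gives $\rho_{\beta+1}$. An element of $N_{\alpha+1}$ has the form $[a,f]$, where $a\in N_\alpha$ and $f$ is given by a parameter in the predecessor model. The $u$-images of $a$ and of this parameter are in the ranges of $\rho_\beta$ and $\rho_\eta$. This gives (c). If $\beta+1$ lies in both copies of $\lambda+1$, then $\alpha\in X$, and the argument applies to both $s$ and $t$.

{\em Limit steps.} Let $\beta$ be a limit point of $S$. By 1.3(iii), the tree built so far has a cofinal wellfounded branch $c$. We must show that
\begin{equation}\label{branch}
c=\{\xi\in S:\xi<^*\beta\}.
\end{equation}
Choose $u$ whose range meets $c$ cofinally. Put $c_0=\{\xi:u(\xi)\in c\}$ and $\alpha=\sup c_0$. By (a) and the elementarity of $u$, $c_0$ is a cofinal branch of $\U\res\alpha$ with finitely many drops. By (b) and (c), the maps
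$$\rho_{u(\xi)}^{-1}\circ u:N_\xi\to M_{u(\xi)}\qquad(\xi\in c_0)$$
are defined and commute with the branch embeddings. They therefore embed the direct limit along $c_0$ into the direct limit along $c$. So $c_0$ is a wellfounded branch, and $c_0=[0,\alpha)_U$ by 1.3(i).

Thus every node of $u[c_0]$ is $<^*u(\alpha)$. Now $\beta$ is the least element of $S$ above $u[\alpha]$, so the previous subclaim gives $\beta\le^*u(\alpha)$. Hence every node of $u[c_0]$ is $<^*\beta$. As $u[c_0]$ is cofinal in $c$, (\ref{branch}) follows.

Let $M_\beta$ be the direct limit along $c$. Write $\beta=v(\alpha')$. The drops on the branch of $\U^*$ to $\beta$ are the $v$-images of the finitely many drops on $[0,\alpha']_U$, so they all occur in $S$. For $\xi\in c$ past these drops, define
$$\rho_\beta\circ i^\X_{\xi\beta}=i^{\U^*}_{\xi\beta}\circ\rho_\xi .$$
This is a near embedding. The agreement in (b) holds because, in both trees, critical points late on $c$ exceed the length of any given earlier extender. For (c), each element of $N_{\alpha'}$ comes from some $N_\xi$ with $\xi<_U\alpha'$. Then $v(\xi)\in c$ by (\ref{branch}), and we apply (c) at $v(\xi)$. This proves the subclaim.

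\medskip
Let $\rho$ be the map at the last node $s(\lambda)=t(\lambda)$. By (c), $s(Q)=t(Q)$ is $\rho(R)$ for some proper initial segment $R$ of the last model of $\X$. The restriction of $\rho$ to $R$ is fully elementary into $s(Q)$. By (c) again, we may define
$$\sigma=\rho^{-1}\circ s\circ i,\qquad \tau=\rho^{-1}\circ t\circ i .$$
These are elementary maps from $P$ to $R$, and $R$ is a mouse by 1.3(iv).

Take $a,B,D$ as in the claim. Since $s(i)=t(i)$, we have
$$\sigma(a)\in\tau(D)\iff s(i(a))\in t(i(D))\iff s(a)\in t(D).$$
The sets $D$ and $B$ agree on $X\cap[\omega_1]^n=[\gamma]^n$, and $s(a)\in t([\omega_1]^n)$. So (\ref{fs}) gives $s(a)\in t(D)\iff s(a)\in t(B)$. Finally $t(B)=s(B)$, so the last condition says that $a\in B$. This proves Claim 4.

\medskip
We now choose the model in which to apply 1.7. Let $\langle Y_\xi:\xi<\omega_1\rangle$ be a continuous chain of countable hulls with $\langle Y_\eta:\eta\le\xi\rangle\in Y_{\xi+1}$, and let $Y$ be its union. Let $x_\xi$ be the $<$-least real coding the collapses of the $Y_\eta$, for $\eta\le\xi$, together with the maps induced by inclusion. Let $A\subseteq\omega_1$ code $\langle x_\xi:\xi<\omega_1\rangle$ in successive blocks of length $\omega$.

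Then $L[A]$ computes $\omega_1$ correctly. It contains the collapse of $Y$, and so contains every subset of $\omega_1$ in $Y$. Conversely, each real of $L[A]$ lies in some $L[A\cap\xi]$ with $\xi<\omega_1$. The reals of $L[A\cap\xi]$ form a countable set, by sharps, and this set belongs to $Y$. Hence $L[A]$ and $Y$ have the same reals.

By $(*)$, 1.5 and 1.7 apply in $L[A]$. Let $K_0=(K|\omega_1)^{L[A]}$, and let $W\in L[A]$ be given by 1.7.

\hd{Claim 5:} Some $\vec B\in L[A]$ captures $K_0$.\medskip

$J_{\omega_1}(\mathbb R)^{L[A]}$ is the collapse of $Y\cap J_{\omega_1}(\mathbb R)$. So the definition in 1.5, read over $J_{\omega_1}(\mathbb R)$, gives a set $I\in Y$ such that $I\cap Y$ consists of the proper initial segments of $K_0$. By elementarity, $I$ is a set of countable premice linearly ordered by end extension. Thus $|I|\le\aleph_1$ and $I\subseteq Y$. It follows that $K_0\in Y$.

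In $L[A]$, collapse an elementary substructure of $W$ of size $\aleph_1$ which includes $\omega_1$. The result extends $K_0$, and it is a mouse in $V$ by 1.3(ii). By Claim 3, some sequence captures $K_0$. There is then such a sequence in $Y$, and it belongs to $L[A]$. This proves Claim 5.

\medskip
Fix such a $\vec B$. Use G\"odel coding to regard the $B_\xi$ also as subsets of $[\omega_1]^n$. For $\gamma<\omega_1$ and $D\in\pw([\gamma]^n)\cap K_0$, let $\hat D$ be the first $B_\xi$ with $B_\xi\cap[\gamma]^n=D$, if there is one. Define $E_\gamma$ by
$$D\in(E_\gamma)_a\iff a\in\hat D\qquad(a\in[\omega_1]^n).$$
Let $C$ be the set of $\gamma$ for which $E_\gamma$ is a $(\gamma,\omega_1)$-extender over $K_0$ whose ultrapower map sends $K_0|\gamma$ to $K_0$. Both $C$ and the sequence of the $E_\gamma$ belong to $L[A]$.

\hd{Claim 6:} If $X$ is a countable hull containing $K_0$ and $\vec B$, and $\gamma=X\cap\omega_1$, then $\gamma\in C$. Moreover $\hat D\in X$ for all $D\in\pw([\gamma]^n)\cap K_0$.\medskip

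Since $\vec B$ captures $K_0$, each $\hat D$ is $B_\xi$ for some $\xi<\gamma$, and so lies in $X$. Thus $\hat D=\pi(D)$, where $\pi$ is the inverse of the collapse of $X$. So $E_\gamma$ is the extender of length $\omega_1$ derived from $\pi$, restricted to sets in $K_0$.

Any $f:[\gamma]^n\to K_0|\gamma$ in $K_0$ is coded by a subset of $\gamma$ in $K_0$, so is in the domain of $\pi$. The map $[a,f]\mapsto\pi(f)(a)$ embeds the image of $K_0|\gamma$ into $\pi(K_0|\gamma)=K_0$. Taking $f$ to be the canonical enumeration of $K_0|\gamma$ shows that it is onto. This proves Claim 6.

\medskip
By 1.7, for every $\gamma\in C$, $L[A]$ believes that $(W,\Ult(W,E_\gamma),\omega_1)$ is not iterable. Each of these $\aleph_1$ failures has a countable witness. In $L[A]$, collapse an elementary substructure of a large rank initial segment which has size $\aleph_1$, includes $\omega_1$, and contains $W$ and $\vec B$. Let $P$ be the image of $W$. Then $P|\omega_1=K_0$, and the collapse fixes each $E_\gamma$. By 1.3(ii), $P$ is a mouse in $V$, and in $V$
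\begin{equation}\label{bad}
(P,\Ult(P,E_\gamma),\omega_1)\text{ is not iterable, for any }\gamma\in C.
\end{equation}

By Claim 2, a countable mouse $N$ outiterates $P$. The comparison provides $\U$ and $i:P\to Q$ as in Claim 4. Let $X$ be a countable hull containing these objects, $K_0$ and $\vec B$. Put $\gamma=X\cap\omega_1$, and take $R,\sigma,\tau$ from Claim 4. By Claim 6 and (\ref{key}), $\gamma\in C$ and
$$D\in(E_\gamma)_a\iff\sigma(a)\in\tau(D)$$
for all $a\in[\omega_1]^n$ and $D\in\pw([\gamma]^n)\cap P$. By \L o\'s's theorem,
$$k([a,f])=\tau(f)(\sigma(a))$$
defines an elementary map $k:\Ult(P,E_\gamma)\to R$.

For $\xi<\omega_1$ we have $k(\xi)=\sigma(\xi)$. Both $P$ and $\Ult(P,E_\gamma)$ begin with $K_0$, whose elements are enumerated in order type $\omega_1$ by the canonical wellorder. So $k$ and $\sigma$ agree on $K_0$.

The two models of the phalanx in (\ref{bad}) are thus embedded into the single mouse $R$, by maps which agree below the exchange ordinal. Normal trees on any countable phalanx embedded in it therefore copy to normal trees on $R$. So the phalanx is iterable, contradicting (\ref{bad}). $\Box$

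\hd{2.2. Corollaries} (ZFC + every real has a sharp){\bf :}

(i) If $u_2=\aleph_2$, then there is an inner model with a Woodin cardinal. So the consistency of $u_2=\aleph_2$ with our background theory implies that of a Woodin cardinal.

(ii) If there is no inner model with a Woodin cardinal, then $T_2$ has size $\aleph_1$, and every $\mathbf\Sigma^1_3$ set is a union of $\aleph_1$ Borel sets.

(iii) If $u_2=\aleph_2$ and every subset of $\omega_1$ has a sharp, then $\mathbf\Delta^1_2$ determinacy holds, and $L[T_2]$ has an inner model with a Woodin cardinal.

\medskip\noindent Proof: (i) is immediate from 2.1. For (ii), we get $u_2<\aleph_2$. So $\mathbf\Sigma^1_3$ sets are $\aleph_1$-Suslin, and such sets are unions of $\aleph_1$ Borel sets.

For (iii), fix a real $z$ and take $A$ from 2.1. A countable hull of $A^\sharp$ collapses to $(A\cap\gamma)^\sharp$ for some $\gamma$, and $L[A\cap\gamma]$ satisfies the same sentences about $z$ as $L[A]$. So $L[A\cap\gamma]$ contains some $Q\subseteq\delta$ with $z\in L[Q]$ and $\delta$ Woodin in $L[Q]$. The least such pair is definable from $A\cap\gamma$ and $z$, so $\delta$ is countable.

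As $Q^\sharp$ exists, there is $g\in V$ which is $\mathrm{Coll}(\omega,\delta)$-generic over $L[Q]$. By a theorem of Woodin (see \cite{Ne}), $L[Q][g]$ satisfies $\Delta^1_2(z)$ determinacy. By Shoenfield absoluteness, its winning strategies for the $\Delta^1_2(z)$ games of $V$ are winning in $V$. Finally, the existence of a countable $Q$ as above, for $z=0$, is a $\Sigma^1_3$ statement, and $L[T_2]$ is $\Sigma^1_3$ correct. $\Box$

\hd{2.3. Remark:} The theorem stops short of an equiconsistency, since the known upper bound uses more than one Woodin cardinal alone. I also do not know whether the sharps for subsets of $\omega_1$ can be omitted from 2.2(iii). They are used only to reflect the Woodin cardinal of 2.1 to a countable ordinal. The proof of 2.1 does not do this by itself, because it needs $(*)$ both to form $K$ in $L[A]$ and to iterate through uncountable trees.

\end{document}
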